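\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\eps}{\boldsymbol{\epsilon}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
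\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Higgs}{Higgs}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{displaytheorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{conjecture}{Wild Counting Conjecture}
\newtheorem*{displaycorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Wild local systems and irregular Higgs bundles]{Counting wildly ramified local systems\\ by irregular Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a curve over a finite field, the $\ell$-adic local systems with prescribed generic tame monodromy are counted, up to a power of $q$, by logarithmic Higgs bundles. We prove the corresponding formula for wild monodromy, with irregular Higgs bundles in place of logarithmic ones. It holds for all generic multiplicity-free monodromy of rank $n<p$, whatever the slopes, and in every characteristic for monodromy of simple supercuspidal type. The last case settles a conjecture of H.~Yu.
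\end{abstract}

\maketitle

\section{Introduction}

In 1981, Drinfeld \cite{Dri81} counted the irreducible $\ell$-adic local systems of rank $2$ on a projective curve that are fixed by a power of Frobenius. His answer looks like the number of points of a variety, and Deligne \cite{Del15} proposed that this persists in higher rank and with ramification.

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\FF_q$, of characteristic $p$, and let $S$ be a finite set of closed points. Prescribe local monodromies $\fR$ of rank $n$ along $S$, and let $\Loc(\fR)$ be the set of irreducible local systems on $(C\smallsetminus S)_{\overline\FF_q}$ with these monodromies. When $\fR$ is tame, multiplicity-free and generic, H.~Yu \cite{Yu23c}, extending a theorem of Arinkin, identified the variety:
\begin{equation}\label{eq:main}
|\Loc(\fR)^{\Fr^k}| = q^{-kD}\,|\Higgs^e(\cO)(\FF_{q^k})| \qquad\text{for all } k\geq 1 .
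\end{equation}
Here $\Higgs^e(\cO)$ is the $2D$-dimensional space of stable Higgs bundles of degree $e$ prime to $n$, with simple poles along $S$ and residues in fixed conjugacy classes $\cO$. This is a numerical counterpart of Simpson's correspondence. For wild monodromy, Yu made the following prediction in a paper devoted to rank $2$ \cite[\S1.1]{Yu23b}.

\begin{conjecture}
Suppose that each local monodromy comes from the Langlands parameter of a simple supercuspidal representation. Then \eqref{eq:main} holds, for some $D$, with Higgs fields having poles of higher order and polar parts in fixed coadjoint orbits.
\end{conjecture}

The other exact counts closest to \eqref{eq:main} are also tame: the unramified case \cite{Yu23a}, principal unipotent monodromy \cite{DF13}, and rank $2$ \cite{Yu23b}. Yu mentions a private note of Z.~Yun on some wild cases, which we have not seen.

We attach to a local monodromy certain coadjoint orbits of $\GL_n(O_x)$, which we call its \emph{logarithms}, and prove:

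\begin{maintheorem}
Let $\fR$ be generic and multiplicity-free of rank $n$. Assume that
\begin{enumerate}
\item[(a)] $p>n$, or
\item[(b)] each local monodromy is tame or of simple supercuspidal type.
\end{enumerate}
Let $\cO=(\cO_x)_{x\in S}$ be a family of logarithms of $\fR$ with generic residues. Then \eqref{eq:main} holds for every $e$ prime to $n$, with
\[
D=n^2(g-1)+1+\tfrac12\sum_{x\in S}\deg(x)\dim\cO_x .
\]
\end{maintheorem}

In case (a) nothing is assumed about the wild part of $\fR$. Its slopes may be fractional and larger than $p$, and Frobenius may permute its irreducible constituents. In this case $\dim\cO_x$ is the Artin conductor of $\End\fR_x$, so $2D=\dim H^1(C_{\overline\FF_q},j_*\End\cL)$ for any $\cL\in\Loc(\fR)$, where $j$ is the inclusion of $C\smallsetminus S$.

The genericity conditions (Section \ref{sec:notation}) ensure that no local system or Higgs bundle in question is reducible. If one local monodromy is irreducible, they reduce to the necessary conditions on the determinant and on the total residue. In particular, (b) proves the Conjecture in every rank and characteristic. In case (a), logarithms with generic residues exist whenever one monodromy is irreducible or $q$ is large (Lemma \ref{lem:residues}). We do not treat non-generic $\fR$, or general wild monodromy for $p\leq n$. Unlike Yu in the tame case, we require the residues to be generic.

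Two consequences can be read off at once.

\begin{displaycorollary}
In the setting of the Main Theorem, $|\Higgs^e(\cO)(\FF_q)|$ is divisible by $q^D$. Moreover, $\Loc(\fR)$ has a point with finite Frobenius orbit if and only if $\Higgs^e(\cO)(\overline\FF_q)\neq\varnothing$.
\end{displaycorollary}

Our approach comes from Chan's proof of the scalar product formula for parahoric Deligne--Lusztig induction \cite{Cha24}. She does not treat a character $\theta$ of a torus as a whole. She cuts the induced representation into layers along a Howe factorization of $\theta$, handles each layer at its own depth using genericity, and shows separately that the rest of the group contributes only affine spaces.

We apply this plan to a different scalar product: the multiplicity of the trivial character of $\Aut\cE$, for a vector bundle $\cE$, in the type $\sigma$ attached to $\fR$. The difficulty is that in characteristic $p$ there is no exponential map with which to linearize a character of large depth. The Howe factorization removes this difficulty. Its layer of depth $r$ sees a nilpotent matrix only through eigenvalues of valuation greater than $r/n$, and in that range the truncated exponential is a homomorphism. Treating the layers one by one gives:

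\begin{displaytheorem}\label{thm:A}
Let $p>n$, let $\sigma$ be the type on $\GL_n(O)$ attached to a local monodromy, and let $\cO$ be a logarithm of that monodromy. For every nilpotent $N\in\mathfrak{gl}_n(O)$,
\[
\tr\sigma(\exp N)=|O/\fp|^{-\frac12\dim\cO}\sum_{Y\in\cO}\psi(\tr YN).
\]
\end{displaytheorem}

In depth zero this is Springer's hypothesis \cite{Kaz77,Let05}. Positive-depth versions for unramified tori, under largeness hypotheses on $p$ and $q$, are due to Chan--Oi \cite{CO25} and Ivanov--Nie--Yu \cite{INY25}. Formulas of this shape near the identity go back to Howe and to Murnaghan \cite{Mur96}. What we need, and prove, is a version for all tame tori with a bound on $p$ independent of the depth.

The global step holds one bundle at a time.

\begin{displaytheorem}\label{thm:B}
In the setting of the Main Theorem, let $\cE$ have rank $n$ and degree prime to $n$. The number of points of $\Higgs^{\deg\cE}(\cO)(\FF_q)$ with underlying bundle $\cE$ is $q^D\dim\sigma^{\Aut\cE}$.
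\end{displaytheorem}

The idea of matching the unipotent terms for the group with the nilpotent terms for the Lie algebra is Yu's \cite{Yu23c}, building on Chaudouard \cite{Cha15}. In place of their truncated trace formulas we use a finite inclusion--exclusion, modelled on the plethystic logarithm in \cite{HLR11}. The count of Higgs fields by duality follows \cite{CBV04}.

Summing Theorem \ref{thm:B} over $\cE$ and applying the Langlands correspondence gives the Main Theorem (Section \ref{sec:count}). In Section \ref{sec:variations} we allow repeated constituents and obtain a weighted formula.

\section{Notation}\label{sec:notation}

We assume $n\geq2$ and $S\neq\varnothing$, identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$, and fix a nontrivial character $\psi_0$ of $\FF_q$.

For $x\in S$, let $F_x$ be the completed function field, with ring of integers $O_x$, maximal ideal $\fp_x=(\varpi_x)$, residue field $\ff_x$ and valuation $v$. We drop $x$ when only one place is in play. The character
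\[
\psi(y)=\psi_0\bigl(\tr_{\ff/\FF_q}\res(y\,d\varpi/\varpi)\bigr)
\]
is trivial on $\fp$ and nontrivial on $O$. Put $\fg=\mathfrak{gl}_n(F)$, $\fk=\mathfrak{gl}_n(O)$ and $K=\GL_n(O)$. For a lattice $\mathfrak a\subset\fg$ let $\mathfrak a^\perp=\{Y:\tr(Y\mathfrak a)\subset\fp\}$, so that $\fk^\perp=\varpi\fk$. Integrals over compact groups are taken with total mass $1$.

Via $Y\mapsto Y\,d\varpi/\varpi$, the quotient $\fg/\varpi\fk$ is the space of polar parts of Higgs fields. The stabilizer in $K$ of the class of $\beta\in\fg$ is the unit group of the ring
\[
\fz=\{Z\in\fk:[\beta,Z]\in\varpi\fk\}.
\]
It is therefore connected. So the orbit $\cO$ of $\beta$ is the set of rational points of an algebraic orbit of dimension $\dim\cO=\dim_\ff\fk/\fz$. For $Z\in\fk$ set
\[
\widehat\cO(Z)=|\ff|^{-\frac12\dim\cO}\sum_{Y\in\cO}\psi(\tr YZ).
\]

A \emph{monodromy datum} $\fR$ gives, for each geometric point $\bar x$ of $S$, an $n$-dimensional representation $\fR_{\bar x}$ of the inertia group with finite image, compatibly with Frobenius. Equivalently, it gives for each $x\in S$ such a representation $\tau_x$ which extends to the Weil group $W_{F_x}$. It is \emph{multiplicity-free} if every $\tau_x$ is. For an irreducible smooth representation $\pi$ of $\GL_n(F)$, we write $\tau(\pi)$ for the restriction to inertia of its semisimplified Langlands parameter.

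For a representation $\rho$ of an inertia group with finite image, let $t(\rho)$ be the prime-to-$p$ part of $\det\rho$, viewed as a character of $\varprojlim\mu_m(\overline\FF_q)$.

\begin{definition}
The datum $\fR$ is \emph{generic} if $\prod_{\bar x}t(\fR_{\bar x})=1$, while $\prod_{\bar x}t(\fR'_{\bar x})\neq1$ for all subrepresentations $\fR'_{\bar x}\subset\fR_{\bar x}$ of a common dimension $m$ with $0<m<n$.
\end{definition}

This product is trivial for the semisimplified monodromies of any local system \cite[2.10]{Del15}. So a local system with generic monodromy is irreducible. Suppose $\fR'$ is compatible with Frobenius, and let $\omega'_x$ be the character of $O_x^\times$ attached to its determinant. By class field theory, $\prod t(\fR'_{\bar x})=1$ if and only if $\prod\omega'_x$ is trivial on $\FF_q^\times$.

\begin{definition}
A family of orbits $\cO=(\cO_x)$ has \emph{generic residues} if the following hold for all $Y_{\bar x}$ in the corresponding orbits over $\overline\FF_q$.
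\begin{enumerate}
\item[(G1)] The residues of the traces of the $Y_{\bar x}$ sum to zero.
\item[(G2)] If $0<m<n$ and all $Y_{\bar x}$ are block upper triangular of type $(m,n-m)$, then the residues of the traces of the upper left blocks have nonzero sum.
\end{enumerate}
\end{definition}

Let $\Higgs^e(\cO)(\FF_{q^k})$ be the set of isomorphism classes of pairs $(\cE,\varphi)$ on $C_{\FF_{q^k}}$, where $\cE$ has rank $n$ and degree $e$, and $\varphi$ is a section of $\End\cE\otimes\Omega$ away from $S$ with polar parts in $\cO$. If the residues are generic, the residue theorem shows that $\varphi$ preserves no proper nonzero subbundle, even over $\overline\FF_q$. Hence $(\cE,\varphi)$ is stable and its automorphisms are scalars.

\section{Types and logarithms}\label{sec:types}

Fix a place and a local monodromy $\tau$, not necessarily multiplicity-free. In this section we assume that $p>n$ or that $\tau$ is tame.

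\subsection{Definitions}

We can write $\tau$ as the restriction to inertia of $\bigoplus_i\Ind_{W_{L_i}}^{W_F}\theta_i$, where the $(L_i/F,\theta_i)$ are admissible pairs \cite{BH05}. Put $L=\prod L_i$ and $\theta=\prod\theta_i$. Identify $\fg$ with $\End_F(L)$ and $\fk$ with $\End_O(O_L)$. Let $\Sigma$ be the set of $F$-algebra maps $L\to F^{\mathrm{sep}}$, and put $v(y)=\min_{a\in\Sigma}v(a(y))$ for $y\in L$.

By \cite{How77} and \cite[Proposition 3.6.7]{Kal19}, $\theta$ has a \emph{Howe factorization}. This consists of \'etale algebras
\[
L=E_{-1}\supseteq E_0\supsetneq\cdots\supsetneq E_d=F,
\]
numbers $0=r_{-1}<r_0<\cdots<r_{d-1}$, and characters $\phi_j$ of $E_j^\times$ for $0\leq j\leq d$. Say that a pair $(a,a')$ in $\Sigma$ has \emph{level} $j$ if $a$ and $a'$ agree on $E_{j+1}$ but not on $E_j$. The requirements are:
\begin{enumerate}
\item $\theta$ and $\prod_j\phi_j\circ N_{L/E_j}$ agree on $1+\fp_L$.
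\item For $0\leq j<d$, the character $\phi_j$ has depth $r_j$. For $v(y)\geq r_j$ it is given by $\phi_j(1+y)=\psi(\tr_{E_j/F}by)$, where $v(a(b)-a'(b))=-r_j$ for all pairs of level $j$.
\end{enumerate}
By admissibility, each $L_i$ is unramified over the image of $E_0$. For tame $\tau$ we take $d=0$ and $\phi_0=1$.

Write $\exp t=\sum_{i<p}t^i/i!$. If $p>n$ and $r>0$, then $\exp$ is a homomorphism on elements of valuation $>r/n$, modulo terms of valuation $>r$. So the elements $\beta_0,\dots,\beta_{d-1}$ below exist.

\begin{definition}\label{def:log}
A \emph{logarithm} of $\tau$ is the orbit in $\fg/\varpi\fk$ of an element $\beta=\sum_{j=-1}^d\beta_j$, with $\beta_j\in E_j$, such that:
\begin{enumerate}
\item for $0\leq j<d$, we have $\phi_j(\exp y)=\psi(\tr_{E_j/F}\beta_jy)$ for all $y\in E_j$ with $v(y)>r_j/n$;
\item $\beta_{-1}\in O_L$, and $a(\beta_{-1})-a'(\beta_{-1})$ is a unit for all pairs of level $-1$.
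\end{enumerate}
There is no condition on $\beta_d\in F$.
\end{definition}

Condition (2) can be met if $|\ff|\geq n$, and in particular if $p>n$. Since $v(\beta_j)\geq-r_j$ for $j<d$, we have
\begin{equation}\label{eq:roots}
v(a(\beta)-a'(\beta))=-r_j\qquad\text{for all pairs of level } j\geq-1 .
\end{equation}

Next we define the type. An element $Z\in\fg$ has a matrix $(Z_{aa'})$ indexed by $\Sigma$. Choose $t_i\in[0,1/n)$ with irrational differences, and put $t_a=t_i$ if $a$ factors through $L_i$. Let
\[
\fg_s=\{Z\in\fg: v(Z_{aa'})+t_a-t_{a'}\geq s\text{ for all }a,a'\},
\]
and define $\fg_{s+}$ by strict inequalities. This is the Moy--Prasad filtration at a point in the apartment of $L^\times$. It is multiplicative, $\fg_s^\perp=\fg_{(-s)+}$, and $\varpi\fk\subset\fg_{0+}\subset\fg_0\subset\fk$.

Let $\fg^j=\End_{E_j}(L)$, and let $\fw^j$ consist of the matrices supported on pairs of level $j$. Then $\fg^{j+1}=\fg^j\oplus\fw^j$. This decomposition is orthogonal for the trace form and compatible with the filtration. Let $\pr_j\colon\fg\to\fg^j$ be the orthogonal projection; it is a map of $\fg^j$-bimodules. By \eqref{eq:roots},
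\begin{equation}\label{eq:ad}
[\beta,\fw^j_s]=\fw^j_{s-r_j}\qquad(-1\leq j<d).
\end{equation}
With all sums over $0\leq j<d$, put
\begin{align*}
\fj&=\fg^0_0\oplus\textstyle\bigoplus\fw^j_{r_j/2},&
\fj^+&=\fg^0_0\oplus\textstyle\bigoplus\fw^j_{r_j/2+},\\
\fj^1&=\fg^0_{0+}\oplus\textstyle\bigoplus\fw^j_{r_j/2},&
\fh&=\fg^0_{0+}\oplus\textstyle\bigoplus\fw^j_{r_j/2+}.
\end{align*}
Then $\fj^+\subset\fj$ are rings, $\fj^1$ and $\fh$ are ideals of $\fj$, and $\fj^1\fj^1\subset\fh$. Let $J=\fj^\times$, $J^+=(\fj^+)^\times$ and $J^1=1+\fj^1$.

The quotient $\sm=\fj/\fj^1$ is a product of matrix algebras, one for each $i$. In it, the residue algebra $\ff_L$ of $L$ is an elliptic Cartan subalgebra and $\beta_{-1}$ is regular. Put $\sM=\sm^\times$.

Let $\beta_+=\beta-\beta_{-1}$. It commutes with $\fg^0$ and satisfies \eqref{eq:ad} for $j\geq0$. Hence
\[
B(Z,Z')=\tr(\beta_+[Z,Z'])\bmod\fp
\]
is a symplectic form on $\sV=\fj/\fj^+=\fj^1/\fh$. The space $\sV$ is an $\sm$-bimodule, and
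\begin{equation}\label{eq:adjoint}
B(z\xi,\xi')=B(\xi,\xi'z)\qquad(z\in\sm,\ \xi,\xi'\in\sV).
\end{equation}

\subsection{Properties}

Let $\pi_i$ be the supercuspidal representation with parameter $\Ind\theta_i$, and let $M=\prod\GL_F(L_i)$. We use the following known result.

\begin{theorem}[\cite{BH05,Yu01,Fin21,KY17}]\label{thm:KY}
There are a representation $\kappa$ of $J$ of dimension $|\sV|^{1/2}$ and an irreducible cuspidal representation $\rho$ of $\sM$ with the following properties.
\begin{enumerate}
\item On $J^+$ we have $\kappa=\vartheta\otimes\omega$. Here $\vartheta(g)=\prod_{j=0}^d\phi_j(\det_{E_j}\pr_jg)$, and $\omega$ is the Weil representation of $(\sV,\psi\circ B)$, pulled back along the conjugation action of $\sM$.
\item For $\xi\in\fj^1$, the operator $\kappa(1+\xi)$ is a scalar multiple of the Heisenberg operator attached to the class of $\xi$ in $\sV$.
\item The pair $(J,\kappa\otimes\rho)$ is a cover of a type for the inertial class of $\bigotimes\pi_i$ in $M$. That type occurs in $\bigotimes\pi_i$ with multiplicity one.
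\end{enumerate}
\end{theorem}

Parts (1) and (2) describe J.-K.~Yu's representation attached to the $\phi_j$. By \cite{BH05}, $\pi_i$ is the representation attached to $\theta_i$ twisted by a tamely ramified character; see \cite{OT21} for the translation into Yu's language. The twist changes only $\rho$, which we never need to identify. The cover property is \cite[Theorem 7.5]{KY17}, and our condition on the $t_i$ supplies its genericity hypothesis. For tame $\tau$ we have $\kappa=1$, and the theorem is the depth-zero theory of Morris and Moy--Prasad, valid for all $p$.

Set $\Lambda=\kappa\otimes\rho$ and $\sigma=\Ind_J^K\Lambda$.

\begin{proposition}\label{prop:type}
An irreducible representation $\pi$ of $\GL_n(F)$ satisfies $\Hom_K(\sigma,\pi)\neq0$ if and only if $\tau(\pi)\cong\tau$. If $\tau$ is multiplicity-free, this space then has dimension one.
\end{proposition}

\begin{proof}
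By the theory of covers \cite{BK98}, $\dim\Hom_J(\Lambda,\pi)$ is the number of constituents of the Jacquet module of $\pi$ on $M$ that are unramified twists of $\bigotimes\pi_i$. This number is positive exactly when $\tau(\pi)\cong\tau$. If $\tau$ is multiplicity-free, the $\pi_i$ are pairwise inertially inequivalent, and the geometric lemma shows that it is at most one.
\end{proof}

\begin{lemma}\label{lem:residues}
Let $p>n$. A monodromy datum has a family of logarithms with generic residues if some $\tau_x$ is irreducible, or if $q$ exceeds a bound depending only on $n$ and $\deg S$.
\end{lemma}

\begin{proof}
Work at one place, over $\breve F=\overline\FF_q(\!(\varpi)\!)$. A block triangular element of the orbit lifts to a block triangular matrix conjugate to $\beta+Z$, with $Z\in\fg_{0+}$. By \eqref{eq:roots} the discs $v(t-a(\beta))>0$ are disjoint. By the ultrametric Gershgorin theorem, each of them contains exactly one eigenvalue of $\beta+Z$. So the upper left block determines a factor $L'$ of $L\otimes\breve F$ of degree $m$, and its trace is congruent to $\tr_{L'}\beta$ modulo $\fp$.

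If $\tau$ is irreducible, then $L\otimes\breve F$ is a field and (G2) is vacuous. We then arrange (G1) by adding a constant to $\beta_d$.

In general, let the $\beta_{-1}$ vary in the algebras $\ff_L$. Over $\overline\FF_q$ this gives one coordinate $b_c$ for each field factor $c$ at each geometric point. The residue of $\tr_{L'}\beta$ is a constant plus $\sum_{c\subset L'}\deg(c)\,b_c$, where $0<\deg(c)<p$. So (G1) defines a rational affine hyperplane, whose equation involves every coordinate. Condition (G2) and Definition \ref{def:log}(2) exclude a bounded number of other hyperplanes. None of these is parallel to the first: each either omits a coordinate, or has two opposite coefficients, and the latter would force $p\mid n$. The complement has a rational point for large $q$.
\end{proof}

\begin{remark}\label{rem:basechange}
Admissible pairs and Howe factorizations pull back along the norm of an unramified extension of $F$, and the norm of $\exp y$ is congruent to the exponential of the trace of $y$. So the same $\beta$ defines a logarithm after any extension of the constant field.
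\end{remark}

\section{Springer's hypothesis for types}\label{sec:springer}

Let $u(t)=\exp t$ if $p>n$, and $u(t)=1+t$ otherwise. The following statement contains Theorem \ref{thm:A}.

\begin{theorem}\label{thm:springer}
Let $\tau$ be as in Section \ref{sec:types}, and let $\cO$ be a logarithm of $\tau$. Then
\begin{equation}\label{eq:springer}
\tr\sigma(u(N))=\widehat\cO(N)\qquad\text{for all nilpotent } N\in\fk .
\end{equation}
If $\tau$ is multiplicity-free, then $\dim\cO$ is the Artin conductor of $\End\tau$.
\end{theorem}

We treat the layers of positive depth in Section \ref{subsec:layers}, pass from $J$ to $K$ in Section \ref{subsec:induction}, and conclude in Section \ref{subsec:conclusion}. We will use repeatedly that $N$ and $u(N)$ are polynomials in each other with coefficients in $\FF_p$.

\subsection{The layers of positive depth}\label{subsec:layers}

Here $p>n$. For $N\in\fj$, let $\bar N$ be its image in $\sm$. Let $\lambda$ and $\varrho$ be left and right multiplication by $\bar N$ on $\sV$. They commute, and by \eqref{eq:adjoint} they are adjoint to each other. Put $\Delta=\lambda-\varrho$.

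\begin{lemma}\label{lem:linear}
If $N\in\fj^+$ is nilpotent, then $\vartheta(\exp N)=\psi(\tr\beta_+N)$.
\end{lemma}

\begin{proof}
We match the factors of the two sides one at a time. For $j=d$ both are trivial, since $\det\exp N=1$ and $\tr N=0$.

Let $0\leq j<d$. For $Z\in\fj^+$ we have $Z-\pr_jZ\in\fg_{r_j/2+}$. Since $\pr_j$ is a bimodule map, it induces a ring homomorphism $\fj^+\to\fg^j_0/\fg^j_{r_j+}$. So $N_j=\pr_jN$ satisfies
\[
N_j^n\in\fg^j_{r_j+},\qquad \pr_j(\exp N)\equiv\exp N_j\pmod{\fg^j_{r_j+}} .
\]
The first relation shows that every eigenvalue of $N_j$ has valuation $>r_j/n$. Hence $\det_{E_j}\exp N_j$ is congruent to $\exp(\tr_{E_j}N_j)$ modulo terms of valuation $>r_j$, and $v(\tr_{E_j}N_j)>r_j/n$. By Definition \ref{def:log},
\[
\phi_j(\det\nolimits_{E_j}\pr_j\exp N)=\psi(\tr\beta_jN_j)=\psi(\tr\beta_jN).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:weil}
If $\bar N$ is nilpotent, then
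$\tr\omega(\exp\bar N)=|\sV|^{-1/2}\sum_{\xi\in\sV}\psi(\tfrac12B(\Delta\xi,\xi))$.
\end{lemma}

\begin{proof}
Let $\sW$ be maximal among the isotropic subspaces stable under $\lambda$ and $\varrho$. Then $\sW^\perp$ is also stable. If $\sW^\perp/\sW$ were nonzero, it would contain a nonzero vector killed by $\lambda$ and $\varrho$, contradicting maximality. So $\sW$ is Lagrangian. Summing over cosets of $\sW$ turns the right-hand side into
\begin{equation}\label{eq:gauss}
\sum_{\xi\in\sV/\sW,\ \Delta\xi\in\sW}\psi(\tfrac12B(\Delta\xi,\xi)).
\end{equation}

The element $\exp\bar N$ acts on $\sV$ by $s=\exp(\lambda)\exp(\varrho)^{-1}$, which is unipotent and preserves $\sW$. In the Schr\"odinger model attached to $\sW$ \cite{Ger77},
\[
\tr\omega(s)=\sum_{\xi\in(\sV/\sW)^s}\psi(\tfrac12B((s-1)\xi,\xi)).
\]
The sign convention inside $\psi$ does not matter: $\exp\bar N$ is conjugate to its inverse in $\sM$, so the trace is real.

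Now $s-1=h(\lambda,\varrho)\Delta$, where
\[
h(y,z)=\frac{\exp y-\exp z}{(y-z)\exp z}\in\FF_p[[y,z]],\qquad h(y,y)\equiv1\pmod{y^{p-1}} .
\]
The operator $h(\lambda,\varrho)$ is invertible and preserves $\sW$. So $\xi\in(\sV/\sW)^s$ if and only if $\Delta\xi\in\sW$. For such $\xi$ we have $h(\varrho,\lambda)\xi\equiv h(\lambda,\lambda)\xi$ modulo $\sW$. Also $h(\lambda,\lambda)=1$, because $\lambda^n=0$ and $n\leq p-1$. Therefore
\[
B((s-1)\xi,\xi)=B(\Delta\xi,h(\varrho,\lambda)\xi)=B(\Delta\xi,\xi),
\]
and the trace equals \eqref{eq:gauss}.
\end{proof}

\begin{proposition}\label{prop:kappa}
If $N\in\fj$ is nilpotent, then
\[
\tr\kappa(\exp N)=\dim\kappa\int_{J^1}\psi(\tr x\beta_+x^{-1}N)\,dx .
\]
\end{proposition}

\begin{proof}
Let $\xi_0$ be the class of $N$ in $\sV=\fj/\fj^+$, and let $x=1+\xi\in J^1$. We have $x\beta_+x^{-1}=\beta_++[\xi,\beta_+]x^{-1}$ and $x^{-1}N\equiv N-\xi N$ modulo $\fh$. Using \eqref{eq:adjoint}, we get
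\[
\tr(x\beta_+x^{-1}N)\equiv\tr(\beta_+N)+B(\xi_0,\xi)+\tfrac12B(\Delta\xi,\xi)\pmod\fp .
\]
So the right-hand side of the proposition is
\begin{equation}\label{eq:rhs}
\psi(\tr\beta_+N)\,|\sV|^{-1/2}\sum_{\xi\in\sV}\psi\bigl(B(\xi_0,\xi)+\tfrac12B(\Delta\xi,\xi)\bigr).
\end{equation}
Both sides are invariant under conjugating $N$ by $J^1$, and the class of $x^{-1}Nx$ in $\sV$ is $\xi_0+\Delta\xi$.

If $\xi_0\in\Delta\sV$, we may thus assume $N\in\fj^+$. The claim then follows from Theorem \ref{thm:KY}(1) and Lemmas \ref{lem:linear} and \ref{lem:weil}.

Suppose $\xi_0\notin\Delta\sV=(\ker\Delta)^\perp$. Translating $\xi$ by $\ker\Delta$ shows that \eqref{eq:rhs} vanishes. On the other side, $N$ is not $J^1$-conjugate into $\fj^+$, so $\exp N$ is not $J^1$-conjugate into $J^+$. Write $\exp N=g(1+\xi)$ with $g\in J^+$ and $\xi\in\fj^1$, and let $s$ be the action of $g$ on $\sV$. Then the class of $\xi$ is not in $(s-1)\sV$. The character of the Heisenberg--Weil representation vanishes at such elements \cite{How73,Ger77}, so $\tr\kappa(\exp N)=0$ by Theorem \ref{thm:KY}(1),(2).
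\end{proof}

\subsection{From $J$ to $K$}\label{subsec:induction}

We state the next lemma abstractly, since we will use it twice.

\begin{lemma}\label{lem:induce}
Let $\fj\subset\fk$ be an $O$-order, let $\fh$ be an open ideal of $\fj$ contained in its radical, and let $\beta\in\fg$. Assume that
\begin{equation}\label{eq:condition}
\fj=\{Z\in\fk:[\beta,Z]\in\fh^\perp\}.
\end{equation}
\begin{enumerate}
\item The group $1+\fh$ acts transitively on $(\beta+\fj^\perp)/\varpi\fk$, and $[\fh:\fz\cap\fh]=[\fk:\fj]$.
\item Let $\Lambda$ be a representation of $J=\fj^\times$ such that
\begin{equation}\label{eq:kirillov}
\frac{\tr\Lambda(u(N))}{\dim\Lambda}=\int_J\psi(\tr g\beta g^{-1}N)\,dg
\end{equation}
for all nilpotent $N\in\fj$. Then the same identity holds for $\Ind_J^K\Lambda$, with $K$ in place of $J$, for all nilpotent $N\in\fk$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking annihilators in \eqref{eq:condition} gives $[\beta,\fh]+\varpi\fk=\fj^\perp$. Hence $[\fh:\fz\cap\fh]=[\fj^\perp:\varpi\fk]=[\fk:\fj]$. For $Z\in\fh$,
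\[
(1+Z)\beta(1+Z)^{-1}-\beta=[Z,\beta](1+Z)^{-1}\in\fj^\perp .
\]
So $1+\fh$ acts on $(\beta+\fj^\perp)/\varpi\fk$. The stabilizer of $\beta$ is $1+(\fz\cap\fh)$, and counting gives transitivity.

By (1), the right-hand side of \eqref{eq:kirillov} vanishes for $N\in\fk\smallsetminus\fj$. For nilpotent $N$, we have $N\in\fj$ if and only if $u(N)\in J$. So \eqref{eq:kirillov} holds for all nilpotent $N\in\fk$ once the character of $\Lambda$ is extended by zero. Averaging over $K$-conjugates gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:springer}}\label{subsec:conclusion}

Springer's hypothesis for general linear groups holds in every characteristic \cite{Kaz77,Let05}; see also \cite[\S2.5]{HLR11}. For the cuspidal representation $\rho$, the regular elliptic element $\beta_{-1}$ and nilpotent $\bar N\in\sm$, it reads
\[
\frac{\tr\rho(u(\bar N))}{\dim\rho}=\int_{\sM}\psi(\tr g\beta_{-1}g^{-1}\bar N)\,dg,
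\qquad \dim\rho=[\sM:\ff_L^\times]\,[\sm:\ff_L]^{-1/2}.
\]
Here $\tr$ is the form induced on $\sm$ by the trace of $\fg$. On each factor it is a nonzero multiple of the usual trace form, because $L$ is tame.

We have $J=J^1(\fg^0_0)^\times$. The second factor centralizes $\beta_+$, and $\psi(\tr g\beta_{-1}g^{-1}N)$ depends only on the image of $g$ in $\sM$. Multiplying the formula above by that of Proposition \ref{prop:kappa} therefore gives \eqref{eq:kirillov}. For tame $\tau$ the proposition is not needed, since $\kappa=1$ and $\beta_+$ is central.

We have $\fh^\perp=O_L\oplus\bigoplus_{j\geq-1}\fw^j_{-r_j/2}$. By \eqref{eq:ad}, $[\beta,Z]\in\fh^\perp$ if and only if $Z\in L+\fj$. Since $L\cap\fk=O_L\subset\fj$, condition \eqref{eq:condition} holds. Lemma \ref{lem:induce} now gives \eqref{eq:springer} up to a constant, and it remains to compare the two sides at $N=0$.

By \eqref{eq:ad} and the inclusion $\varpi\fk\subset\fg_{0+}$, we have $O_L\subset\fz\subset O_L+\fh$. Lemma \ref{lem:induce}(1) then yields
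\begin{align*}
|\cO|&=[K:J]\,[\sM:\ff_L^\times]\,|\sV|\,[\fk:\fj],\\
|\ff|^{\dim\cO}&=[\fk:\fj]^2\,[\sm:\ff_L]\,|\sV| .
\end{align*}
So $\widehat\cO(0)=[K:J]\,|\sV|^{1/2}\dim\rho=\dim\sigma$, which proves \eqref{eq:springer}.

Finally, the second equality, together with $[\fk:\fj]=[\fj^\perp:\varpi\fk]$, gives
\[
\dim\cO=n^2+\dim\fj^\perp/\fh-\dim\ff_L=n^2+\sum_jr_j\dim_F\fw^j-\dim\ff_L ,
\]
where the last step uses \eqref{eq:ad}. The sum over $j$ is the Swan conductor of $\End\tau$, and $\dim\ff_L$ is the number of irreducible constituents of $\tau$. For multiplicity-free $\tau$ the total is the Artin conductor. \qed

\subsection{Simple supercuspidal monodromy}\label{subsec:simple}

Now let $p$ be arbitrary. Let $\fI\subset\fk$ be an Iwahori order with radical $\fP$, and let $\beta$ satisfy $\beta\fI=\fP^{-1}$. Put $\fj=\ff+\fP$ and $\fh=\fP$. Given a character $\chi$ of $\ff^\times$, define a character of $J=\fj^\times$ by
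\[
\Lambda(z(1+Z))=\chi(z)\,\psi(\tr\beta Z)\qquad(z\in\ff^\times,\ Z\in\fP).
\]
This is a maximal simple type \cite{BK93}. The irreducible representations containing it form one inertial class of simple supercuspidal representations, and each contains it once. Their monodromy $\tau$ has Swan conductor $1$ and is irreducible. We say that $\tau$ is \emph{of simple supercuspidal type}, and we call the orbit $\cO$ of $\beta$ a logarithm of $\tau$. Proposition \ref{prop:type} holds for $\sigma=\Ind_J^K\Lambda$. Over an unramified extension of $F$, the monodromy $\tau$ is again of this type, with the same $\beta$ \cite{BH14}.

\begin{proposition}\label{prop:simple}
Formula \eqref{eq:springer} holds for these $\sigma$ and $\cO$, and $\dim\cO=n^2+n-2$.
\end{proposition}

\begin{proof}
We check \eqref{eq:condition}, noting that $\fh^\perp=\fI$. Clearly $[\beta,\fj]\subset\fI$. Conversely, let $Z\in\fk$ satisfy $[\beta,Z]\in\fI$, and suppose $Z\in\fP^m\smallsetminus\fP^{m+1}$ with $m\leq0$. Its leading term is $t\beta^{-m}$ with $t\in\fI/\fP=\ff^n$. This term commutes with the leading term of $\beta$, which permutes the coordinates of $t$ cyclically, so $t$ is a nonzero scalar. If $m<0$, then $Z$ does not preserve the lattice $O^n$. Hence $m=0$ and $Z\in\fj$.

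A nilpotent $N\in\fj$ lies in $\fP$, and $u(N)\equiv1+N$ modulo $\fP^2$. Both sides of \eqref{eq:kirillov} therefore equal $\psi(\tr\beta N)$, and Lemma \ref{lem:induce} applies. Since $\ff\subset\fz\subset\fj$, it gives $|\cO|=[K:J][\fk:\fj]$ and $\dim\cO=2\dim\fk/\fj=n^2+n-2$. So $\widehat\cO(0)=[K:J]=\dim\sigma$.
\end{proof}

Every lift of an element of $\cO$ has all its eigenvalues of valuation $-1/n$, so it is not block triangular. Thus (G2) is vacuous as soon as one place is of this type. Adding an element of $\fI$ to $\beta$ leaves $\Lambda$ unchanged, and in this way we can always arrange (G1).

\section{Higgs fields on a fixed bundle}\label{sec:bundle}

Let $\fR$ be a generic datum satisfying (a) or (b) of the Main Theorem, and let $\cO$ be a family of logarithms with generic residues. We do not yet assume that $\fR$ is multiplicity-free. From now on we write
\[
\fk=\prod_{x\in S}\fk_x,\qquad K=\prod_{x\in S}K_x,\qquad \sigma=\bigotimes_{x\in S}\sigma_x,\qquad\widehat\cO=\prod_{x\in S}\widehat\cO_x .
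\]
Formula \eqref{eq:springer} holds for these products, with the same polynomial $u$ at every place. By Proposition \ref{prop:type} and genericity, $\FF_q^\times$ acts trivially on $\sigma$.

Fix a bundle $\cE$ of rank $n$ and degree prime to $n$, and put $A=\End\cE$. Trivializing $\cE$ over each $O_x$ embeds $A$ in $\fk$. Elements of $A$ have characteristic polynomials in $\FF_q[t]$. The main result of this section is:

\begin{theorem}\label{thm:comparison}
We have
\[
\frac1{q-1}\sum_{a\in A^\times}\tr\sigma(a)=\frac1q\sum_{a\in A}\widehat\cO(a).
\]
\end{theorem}

We first deduce Theorem \ref{thm:B}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Serre duality, a family of polar parts comes from a Higgs field on $\cE$ if and only if it annihilates $A$ under the residue pairing. The Higgs fields with these polar parts then form a torsor under $H^0(\End\cE\otimes\Omega)$, which has $|A|\,q^{n^2(g-1)}$ elements. By orthogonality of characters, the number of Higgs fields with polar parts in $\cO$ is $q^{D-1}\sum_{a\in A}\widehat\cO(a)$. The group $A^\times/\FF_q^\times$ acts freely on them. By Theorem \ref{thm:comparison}, the number of orbits is
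\[
\frac{q^D}{|A^\times|}\sum_{a\in A^\times}\tr\sigma(a)=q^D\dim\sigma^{A^\times}.\qedhere
\]
\end{proof}

\subsection{Two vanishing statements}

\begin{lemma}\label{lem:jacquet}
Let $\epsilon\in\fk$ be an idempotent having the same rank $m$ at every place, with $0<m<n$. No nonzero vector of $\sigma$ is fixed both by $1+\epsilon\fk(1-\epsilon)$ and by all elements $z\epsilon+1-\epsilon$ with $z\in\FF_q^\times$.
\end{lemma}

\begin{proof}
Suppose there is one. Then for each $x$, the invariants of $1+\epsilon\fk_x(1-\epsilon)$ in $\sigma_x$ contain an irreducible representation $\mu'_x\otimes\mu''_x$ of $\GL_m(O_x)\times\GL_{n-m}(O_x)$, and these can be chosen so that the central characters of the $\mu'_x$ have trivial product on $\FF_q^\times$.

Choose irreducible smooth representations $\pi'_x$ of $\GL_m(F_x)$ and $\pi''_x$ of $\GL_{n-m}(F_x)$ containing $\mu'_x$ and $\mu''_x$. By the Iwasawa decomposition, $\Hom_{K_x}(\sigma_x,\pi'_x\times\pi''_x)\neq0$. Applying Proposition \ref{prop:type} to a suitable subquotient gives $\tau_x\cong\tau(\pi'_x)\oplus\tau(\pi''_x)$. The determinant of $\tau(\pi'_x)$ corresponds to the central character of $\mu'_x$. This contradicts the genericity of $\fR$.
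\end{proof}

A \emph{decomposition} is a sequence $\eps=(\epsilon_1,\dots,\epsilon_r)$ of nonzero orthogonal idempotents of $A$ with sum $1$. Put $\fn_{\eps}=\bigoplus_{i<j}\epsilon_i\fk\epsilon_j$, and let $A_{\eps}$ be the centralizer of $\eps$ in $A$. For a locally constant $K$-invariant function $f$ on $\fk$, define
\[
f_{\eps}(a)=\int_{\fn_{\eps}}f(a+Z)\,dZ\quad(a\in A_{\eps}),\qquad
\Log f(a)=\sum_{\eps:\ a\in A_{\eps}}\frac{(-1)^{r-1}}{r}f_{\eps}(a)\quad(a\in A).
\]

\begin{lemma}\label{lem:log}
We have $\Log f(a)=0$ unless $a=z+N$ with $z\in\FF_q$ and $N$ nilpotent.
\end{lemma}

\begin{proof}
Suppose first that the characteristic polynomial of $a$ is a power of an irreducible polynomial of degree $s$. Then $\FF_q[a]$ contains $\FF_{q^s}$, so $\cE_{\overline\FF_q}$ is a sum of $s$ Galois conjugate bundles. Hence $s$ divides both the rank and the degree. So $s=1$ and $a$ has the stated form.

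Otherwise there is an idempotent $\eta\neq0,1$ in $\FF_q[a]$ such that $a$ has coprime characteristic polynomials on $\eta\cE$ and $(1-\eta)\cE$. A decomposition $\eps$ commuting with $a$ commutes with $\eta$. Deleting the zeros from $(\eta\epsilon_i)$ and from $((1-\eta)\epsilon_i)$ gives two nonempty sequences $\eps'$ and $\eps''$.

We claim that $f_{\eps}(a)$ depends only on $(\eps',\eps'')$. Write $\fn_{\eps}=\fn'\oplus\fn''$, where $\fn'$ is the centralizer of $\eta$ and $\fn''$ is the off-diagonal part with respect to $\eta$. The space $\fn'$ depends only on $(\eps',\eps'')$, and $\ad a$ is bijective on $\fn''$. Consider the map
\[
\fn''\times\fn'\to\fn_{\eps},\qquad(Y,Z)\mapsto(1+Y)(a+Z)(1+Y)^{-1}-a .
\]
For the grading by $j-i$, its component of degree $s$ is $[Y_s,a]+Z_s$ plus a function of the components of lower degree. So it is a measure-preserving bijection. Hence $f_{\eps}(a)=\int_{\fn'}f(a+Z)\,dZ$, which proves the claim.

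Let $\eps'$ and $\eps''$ have lengths $b,c\geq1$. The number of $\eps$ of length $r$ giving rise to them is the coefficient of $y^bz^c$ in $(y+z+yz)^r$. Since
\[
\sum_{r\geq1}\frac{(-1)^{r-1}}r(y+z+yz)^r=\log(1+y)+\log(1+z)
\]
has no mixed terms, their contributions cancel.
\end{proof}

\subsection{Proof of Theorem \ref{thm:comparison}}

Let $f$ be the character of $\sigma$, extended by zero from $K$ to $\fk$, and let $f'=\widehat\cO$.

Let $\eps$ have length $r\geq2$. The sum of $f_{\eps}$ over $A_{\eps}$ is $|A_{\eps}^\times|$ times the dimension of the subspace of $\sigma$ fixed by $A_{\eps}^\times$ and $1+\fn_{\eps}$. This is zero by Lemma \ref{lem:jacquet} applied to $\epsilon_1$. The sum of $f'_{\eps}$ over $A_{\eps}$ is proportional to the number of $Y\in\cO$ that annihilate both $\fn_{\eps}$ and $A_{\eps}$. Such a $Y$ would be block upper triangular with respect to $\epsilon_1$ and would annihilate $\epsilon_1$, which (G2) forbids. So only $r=1$ contributes, and
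\[
\sum_{a\in A}f(a)=\sum_{a\in A}\Log f(a),\qquad\sum_{a\in A}f'(a)=\sum_{a\in A}\Log f'(a).
\]

The function $f$ vanishes on nilpotent elements and is invariant under multiplication by $\FF_q^\times$. By (G1), the function $f'$ is invariant under translation by $\FF_q$. Lemma \ref{lem:log} therefore gives
\[
\sum_{a\in A}f(a)=(q-1)\sum_N\Log f(u(N)),\qquad\sum_{a\in A}f'(a)=q\sum_N\Log f'(N),
\]
where $N$ runs over the nilpotent elements of $A$.

The elements $N$ and $u(N)$ commute with the same decompositions $\eps$. For each of them, $u$ maps $N+\fn_{\eps}$ bijectively onto $u(N)+\fn_{\eps}$. This map preserves the measure, because it and its inverse are polynomials over $\FF_p$. Every element of $N+\fn_{\eps}$ is nilpotent, so \eqref{eq:springer} gives $f_{\eps}(u(N))=f'_{\eps}(N)$. Thus the two sums over $N$ agree term by term. \qed

\section{The counting formula}\label{sec:count}

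We keep the hypotheses of Section \ref{sec:bundle} and assume that $\fR$ is multiplicity-free.

\begin{proposition}\label{prop:automorphic}
For every $e$, we have $\sum_{\cE}\dim\sigma^{\Aut\cE}=|\Loc(\fR)^{\Fr}|$, where $\cE$ runs over the isomorphism classes of bundles of rank $n$ and degree $e$.
\end{proposition}

\begin{proof}
Let $\mathbb A$ be the ring of ad\`eles of $C$, with integral subring $\mathbb O$, and fix an id\`ele $c$ of degree $1$. Inflate $\sigma$ to $\GL_n(\mathbb O)$. Let $\mathcal C$ be the space of functions
\[
\Phi\colon\GL_n(\FF_q(C))\backslash\GL_n(\mathbb A)/c^{\mathbb Z}\to\sigma^*
\]
with $\Phi(gh)=\sigma^*(h)^{-1}\Phi(g)$ for $h\in\GL_n(\mathbb O)$. It is graded by the degree modulo $n$, and its piece of degree $e$ is $\mathcal C^e=\prod_{\cE}(\sigma^*)^{\Aut\cE}$.

Every $\Phi\in\mathcal C$ is cuspidal. Indeed, consider its constant term along a standard maximal parabolic subgroup, evaluated at an ad\`elic point of the Levi factor. This vector is fixed by the integral points of the unipotent radical and by the $\FF_q$-points of the centre of the Levi factor. It vanishes by Lemma \ref{lem:jacquet}, which holds equally for $\sigma^*$. The Iwasawa decomposition shows that the constant term vanishes everywhere.

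By \cite{Har74} and multiplicity one, $\mathcal C$ is therefore finite-dimensional and
\[
\mathcal C=\bigoplus_\pi\Hom_{\GL_n(\mathbb O)}(\sigma,\pi),
\]
where $\pi$ runs over the cuspidal representations on which $c$ acts trivially. By Proposition \ref{prop:type}, the nonzero summands are lines. They are indexed by the $\pi$ that are unramified away from $S$ and satisfy $\tau(\pi_x)\cong\tau_x$ for $x\in S$.

By Lafforgue's correspondence and its compatibility with the local one \cite[VI.9, VII.5]{Laf02}, these $\pi$ correspond to the irreducible local systems on $C\smallsetminus S$ with monodromy $\fR$ and determinant trivial on $c$. By genericity, these are geometrically irreducible. Each element of $\Loc(\fR)^{\Fr}$ descends to exactly $n$ of them, and twisting by $\zeta^{\deg}$, for $\zeta\in\mu_n$, permutes the descents simply transitively.

So, under multiplication by the functions $\zeta^{\deg\det}$, the space $\mathcal C$ is a sum of $|\Loc(\fR)^{\Fr}|$ copies of the regular representation of $\mu_n$. The spaces $\mathcal C^e$ are its eigenspaces, and the proposition follows.
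\end{proof}

\begin{proof}[Proof of the Main Theorem]
For $k=1$, sum Theorem \ref{thm:B} over the bundles of degree $e$ and apply Proposition \ref{prop:automorphic}. For general $k$, apply this case to $C_{\FF_{q^k}}$. The hypotheses on $\fR$ and on the residues are geometric, and $D$ is unchanged. The orbits remain logarithms by Remark \ref{rem:basechange} and Section \ref{subsec:simple}.
\end{proof}

In the setting of the Conjecture, suitable orbits exist over every finite field by Section \ref{subsec:simple}. There $\fR$ is generic unless $\prod t(\fR_{\bar x})\neq1$. In that remaining case $\Loc(\fR)$ is empty, and so is $\Higgs^e(\cO)$ if we choose $\cO$ violating (G1).

\section{Variations: repeated constituents}\label{sec:variations}

We used that $\fR$ is multiplicity-free only to know that the summands of $\mathcal C$ are lines. Without this hypothesis, the same moduli space counts local systems with weights.

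Let $\Loc^{\mathrm{ss}}(\fR)$ be the set of irreducible local systems whose local monodromies have semisimplification $\fR$. Let $\cL$ be one of them, and let $\rho$ be an irreducible constituent of $\fR_{\bar x}$ of multiplicity $m$. The unipotent part of the monodromy of $\cL$ acts on the multiplicity space of $\rho$ with Jordan blocks of some sizes $m_1,\dots,m_s$. If $\cL$ is fixed by $\Fr^k$, put
\[
w_k(\cL)=\prod_{(\bar x,\rho)}\frac{m!}{m_1!\cdots m_s!},
\]
with one factor for each orbit of $\Fr^k$ on the pairs $(\bar x,\rho)$.

\begin{theorem}
Let $\fR$ be a generic monodromy datum satisfying (a) or (b), and let $\cO$ be a family of logarithms with generic residues. For all $e$ prime to $n$ and all $k\geq1$,
\[
\sum_{\cL\in\Loc^{\mathrm{ss}}(\fR)^{\Fr^k}}w_k(\cL)=q^{-kD}\,|\Higgs^e(\cO)(\FF_{q^k})| .
\]
\end{theorem}

\begin{proof}
As before, we may take $k=1$. The proof of Theorem \ref{thm:B} in Section \ref{sec:bundle} allows multiplicities. It remains to compute the dimension of the summand of $\mathcal C$ indexed by the cuspidal representation $\pi$ attached to $\cL$.

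Each $\pi_x$ is generic. It is therefore fully induced from essentially square-integrable representations, whose segments have lengths equal to the sizes of the Jordan blocks. By the geometric lemma, the constituents of its Jacquet module on $M$ are indexed by shuffles of these segments. By the proof of Proposition \ref{prop:type}, $\dim\Hom_{K_x}(\sigma_x,\pi_x)$ is the number of shuffles in which the inertial classes appear in a prescribed order. This is the product of the multinomial coefficients above, with one factor for each inertial class. So the summand has dimension $w_1(\cL)$, and the proof of Proposition \ref{prop:automorphic} gives the result.
\end{proof}

\begin{thebibliography}{CBV04}

\bibitem[BH05]{BH05} C.~Bushnell and G.~Henniart, \emph{The essentially tame local Langlands correspondence, I}, J. Amer. Math. Soc. 18 (2005).

\bibitem[BH14]{BH14} C.~Bushnell and G.~Henniart, \emph{Langlands parameters for epipelagic representations of $\GL_n$}, Math. Ann. 358 (2014).

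\bibitem[BK93]{BK93} C.~Bushnell and P.~Kutzko, \emph{The admissible dual of $\GL(N)$ via compact open subgroups}, Ann. of Math. Stud. 129, 1993.

\bibitem[BK98]{BK98} C.~Bushnell and P.~Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998).

\bibitem[Cha24]{Cha24} C.~Chan, \emph{The scalar product formula for parahoric Deligne--Lusztig induction}, arXiv:2405.00671.

\bibitem[CO25]{CO25} C.~Chan and M.~Oi, \emph{Green functions for positive-depth Deligne--Lusztig induction}, arXiv:2506.04449.

\bibitem[Chd15]{Cha15} P.-H.~Chaudouard, \emph{Sur le comptage des fibr\'es de Hitchin}, Ast\'erisque 369 (2015).

\bibitem[CBV04]{CBV04} W.~Crawley-Boevey and M.~Van den Bergh, \emph{Absolutely indecomposable representations and Kac--Moody Lie algebras}, Invent. Math. 155 (2004).

\bibitem[Del15]{Del15} P.~Deligne, \emph{Comptage de faisceaux $\ell$-adiques}, Ast\'erisque 369 (2015).

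\bibitem[DF13]{DF13} P.~Deligne and Y.~Flicker, \emph{Counting local systems with principal unipotent local monodromy}, Ann. of Math. 178 (2013).

\bibitem[Dri81]{Dri81} V.~Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. 15 (1981).

\bibitem[Fin21]{Fin21} J.~Fintzen, \emph{On the construction of tame supercuspidal representations}, Compos. Math. 157 (2021).

\bibitem[G\'er77]{Ger77} P.~G\'erardin, \emph{Weil representations associated to finite fields}, J. Algebra 46 (1977).

\bibitem[Har74]{Har74} G.~Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. 100 (1974).

\bibitem[HLR11]{HLR11} T.~Hausel, E.~Letellier and F.~Rodriguez-Villegas, \emph{Arithmetic harmonic analysis on character and quiver varieties}, Duke Math. J. 160 (2011).

\bibitem[How73]{How73} R.~Howe, \emph{On the character of Weil's representation}, Trans. Amer. Math. Soc. 177 (1973).

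\bibitem[How77]{How77} R.~Howe, \emph{Tamely ramified supercuspidal representations of $\GL_n$}, Pacific J. Math. 73 (1977).

\bibitem[INY25]{INY25} A.~Ivanov, S.~Nie and Z.~Yu, \emph{An alternative construction of character sheaves on parahoric subgroups}, arXiv:2509.18442.

\bibitem[Kal19]{Kal19} T.~Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. 32 (2019).

\bibitem[Kaz77]{Kaz77} D.~Kazhdan, \emph{Proof of Springer's hypothesis}, Israel J. Math. 28 (1977).

\bibitem[KY17]{KY17} J.-L.~Kim and J.-K.~Yu, \emph{Construction of tame types}, in Representation theory, number theory, and invariant theory, Progr. Math. 323, 2017.

\bibitem[Laf02]{Laf02} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[Let05]{Let05} E.~Letellier, \emph{Fourier transforms of invariant functions on finite reductive Lie algebras}, Lecture Notes in Math. 1859, 2005.

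\bibitem[Mur96]{Mur96} F.~Murnaghan, \emph{Local character expansions and Shalika germs for $\GL(n)$}, Math. Ann. 304 (1996).

\bibitem[OT21]{OT21} M.~Oi and K.~Tokimoto, \emph{Local Langlands correspondence for regular supercuspidal representations of $\GL(n)$}, Int. Math. Res. Not. (2021).

\bibitem[Yu23a]{Yu23a} H.~Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. 197 (2023).

\bibitem[Yu23b]{Yu23b} H.~Yu, \emph{Rank 2 $\ell$-adic local systems and Higgs bundles over a curve}, arXiv:2301.13157.

\bibitem[Yu23c]{Yu23c} H.~Yu, \emph{$\ell$-adic local systems and Higgs bundles: the generic case}, arXiv:2304.06637.

\bibitem[Yu01]{Yu01} J.-K.~Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001).

\end{thebibliography}

\end{document}
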